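\documentclass[10pt, a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{Diffusive Relaxation of Two-dimensional Random Surfaces with Hard Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
The single-site Gibbs sampler is studied for real-valued random surfaces subject to a
Lipschitz constraint, in particular for the uniform measure on Lipschitz functions (the
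hammock model). We prove that its spectral gap on an $L\times L$ square with zero boundary
values is of exact order $L^{-2}$, with no logarithmic correction, and that the relaxation
time on any finite subset of $\Z^2$ is at most a constant times the number of sites. The
main step is valid on all graphs of bounded degree. It compares the relaxation time with the
largest eigenvalue of the covariance matrix, and it rests on a Hardy inequality which
controls all nearly frozen configurations, however rare they are.
\end{abstract}

\section{Introduction}
Consider the random surface with law $\mu(d\phi)=p(\phi)\,d\phi$ on $\R^\Lambda$, where
\begin{equation}
\label{eq:model}
p(\phi)\ \propto\ \prod_{\{v,w\}\in E} e^{-V(\phi_v-\phi_w)}\,\one_{\{|\phi_v-\phi_w|\le 1\}} .
\end{equation}
Here, $\Lambda$ is a set of $n$ vertices of a graph, $E$ is the set of edges with at least
one endpoint in $\Lambda$, the heights vanish outside $\Lambda$, and $V\in C^2([-1,1])$ is
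even and convex. The principal example is the
\begin{itemize}
\item \emph{Hammock Model.} For $V=0$, $\phi$ is a uniformly distributed $1$-Lipschitz
function. The model goes back to Brascamp, Lieb and Lebowitz \cite{BLL}. Its delocalization
in two dimensions was proven by Mi\l o\'s and Peled \cite{MP}.
\end{itemize}

\noindent
In the Gibbs sampler, or heat-bath Glauber dynamics, every height is resampled at rate one
from its conditional law given all other heights. For $B\subset\Lambda$ let $\Pi_B$ be the
conditional expectation given the heights outside $B$, and let $\|\cdot\|$ be the norm of
$L^2(\mu)$. The Dirichlet form and the relaxation time, i.e.~the inverse spectral gap, are
\[
\cE(f)=\sum_{v\in\Lambda}\|f-\Pi_{\{v\}} f\|^2,\qquad
\trel=\sup_{f\text{ nonconstant}}\frac{\Var_\mu(f)}{\cE(f)} .
\]
Local reversible dynamics of a rough interface of linear size $L$ is expected to relax
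diffusively, that is, in a time of order $L^2$; see \cite{CMT,AT}. Rigorous results are
available in the following situations.
\begin{itemize}
\item \emph{One-dimensional Interfaces.} The conditional mean of a height is the average of
its two neighbors. This gives an explicit eigenfunction and the exact gap, see \cite{CLL}.
\item \emph{Smooth Potentials without Constraint.} The gap is explicit for Gaussian measures
\cite{Amit}, and cutoff is known for the lattice free field \cite{GG}. If $V''$ is bounded
above and below on $\R$, the bound $O(L^2)$ follows from \cite{ALZ}.
\item \emph{Lozenge Tilings.} A dynamics with nonlocal moves has an explicit eigenfunction
\cite{Wilson}. For local moves the order $L^2$ has been obtained up to logarithmic factors
for almost planar boundary heights \cite{CMT}, and up to $L^{o(1)}$ for the hexagon \cite{AT}.
\item \emph{Convex Bodies.} For $V=0$ the Gibbs sampler is coordinate hit-and-run on a
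polytope. The theorem of Kook and Vempala \cite{KV} bounds $\trel$ by $Cn^2$ times the
Poincar\'e constant of $\mu$. On a square this is at best $O(L^6)$.
\end{itemize}
For \eqref{eq:model} on $\Z^2$ the conditional mean of a height is nonlinear in its
neighbors, and no eigenfunction is known. The conditional laws have moving supports, hence
infinite Fisher information, so they cannot serve as smoothing kernels in the transfer
principle of \cite{AP}. Moreover, there are configurations in which a macroscopic part of the
surface is almost frozen. They are very unlikely, but a bound on the spectral gap has to
cover test functions that are supported on them.

\medskip
\noindent
In this paper we determine the order of the gap. Our main result, Theorem \ref{thm:square},
gives
\begin{equation}
\label{eq:main}
c\,L^2\ \le\ \trel\ \le\ C\,L^2\qquad\text{for }\Lambda=\{1,\dots,L\}^2\subset\Z^2,
\end{equation}
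and $\trel\le C|\Lambda|$ for every finite $\Lambda\subset\Z^2$, with constants depending
only on $V$. It is derived from a comparison that holds on every graph of bounded degree
(Theorem \ref{thm:comparison}): if $\kappa$ is the largest eigenvalue of the covariance
matrix of $\mu$, then
\begin{equation}
\label{eq:comparison}
\kappa\ \le\ \trel\ \le\ C\,(\kappa+n).
\end{equation}

\smallskip
\noindent
As in \cite{KV}, we argue by duality and write a test function as a divergence. We take a
vector field that is tangent to the boundary of the polytope, and we cut it into local
pieces with a partition of unity that depends on the configuration and preserves tangency.
This partition is singular where three consecutive constraints are saturated. The singularity
is absorbed by a Hardy inequality with constant of order $n$, which we obtain from the fact
that Knothe maps between conditioned surfaces move every height by a bounded amount. In two
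dimensions $n=L^2$, so nothing is lost. The Poincar\'e constant of $\mu$ enters through the
recent proof of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL}.

\smallskip
\noindent
Section \ref{subsection:setting} lists the results we quote and reduces the problem to a
decomposition into local terms. The Hardy inequality is proved in section
\ref{subsection:hardy}, and \eqref{eq:comparison} in section \ref{subsection:gap}.
Section \ref{section:lattice} deals with $\Z^2$. There we estimate the size of steep regions
(section \ref{subsection:steep}), bound $\kappa$ from both sides (section
\ref{subsection:cov}), and deduce \eqref{eq:main} (section \ref{subsection:final}).

\section{Relaxation Time and Covariance}

\subsection{The Setting}
\label{subsection:setting}
In this section we make the following assumptions.
\begin{itemize}
\item The graph is simple and connected, with degrees at most $\Delta$ and graph distance $d$.
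\item $\Lambda$ is a finite, nonempty, proper subset of the vertex set.
\item $V\in C^2([-1,1])$ is even and convex, and $V(0)=0$.
\end{itemize}
Constants $c,C>0$ depend only on $\Delta$ and $V$ and may change from line to line. The
\emph{slack} of an edge $e=\{v,w\}$ is $s_e=1-|\phi_v-\phi_w|$. The support of $\mu$ is the
compact polytope $K=\{s_e\ge0\text{ for all }e\in E\}$, and $p$ is even and log-concave. By
Pr\'ekopa's theorem, $\phi_v-\phi_w$ has an even log-concave density on $[-1,1]$, so that
\begin{equation}
\label{eq:slack}
\mu(s_e\le t)\le t\qquad\text{for all }e\in E,\ t>0 .
\end{equation}

The symbol $\nabla$ always denotes the Euclidean gradient in $\R^\Lambda$. For a vector field
$u=(u_v)_{v\in\Lambda}\in H^1(K;\R^\Lambda)$ we set $u_v=0$ for $v\notin\Lambda$ and
\[
\dv_\mu u=\sum_{v}\big(\partial_vu_v+u_v\,\partial_v\log p\big),\qquad
\|\nabla u\|^2=\sum_v\|\nabla u_v\|^2 .
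\]
Note that $|\partial_v\log p|\le C$ in the interior of $K$. We call $u$ \emph{tangent} if its
normal trace on $\partial K$ vanishes. This means that $u_v=u_w$ on every facet of the form
$\{\phi_v-\phi_w=1\}$, $\{v,w\}\in E$. For tangent $u$ and smooth $F$,
\begin{equation}
\label{eq:ibp}
\int F\,\dv_\mu u\,d\mu=-\int u\cdot\nabla F\,d\mu .
\end{equation}

We use the following known results.
\begin{enumerate}[(A)]
\item \emph{The KLS inequality} \cite[Thm.~1.1]{BKL}; see also \cite{BK}. There is a universal
constant $C_0$ such that every log-concave probability measure whose covariance matrix has
largest eigenvalue $\kappa$ satisfies $\Var(g)\le C_0\kappa\|\nabla g\|^2$.
\item \emph{The Neumann problem.} For $f\in L^2(\mu)$ with mean zero there is a tangent field
$u\in H^1(K;\R^\Lambda)$ with
\begin{equation}
\label{eq:neumann}
\dv_\mu u=-f,\qquad \|\nabla u\|\le\|f\|,\qquad \|u\|^2\le C_0\kappa\|f\|^2 .
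\end{equation}
It is the gradient of the solution of the Neumann problem, which lies in $H^2(K)$ because $K$
is convex \cite[Thm.~3.2.1.3]{Grisvard}. The first inequality follows from the Reilly formula
for a log-concave measure on a smooth convex domain \cite{KM}, and passes to $K$ by
approximation from inside. The second one follows from (A).
\item \emph{The four functions theorem} \cite[Thm.~2.1]{KR}. If nonnegative integrable
functions on $\R^k$ satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ for all $x,y$, then
$\int f_1\int f_2\le\int f_3\int f_4$.
\item \emph{Bogovski\u{\i}'s theorem} \cite[Lemma III.3.1]{Galdi}. Let $D\subset\R^k$ be a
bounded convex domain containing a ball of radius $\varrho$. Every $F\in L^2(D)$ with mean
zero is the divergence of some $X\in H^1_0(D;\R^k)$ with
$\|\nabla X\|_{L^2(D)}\le C'\|F\|_{L^2(D)}$, where $C'$ depends only on $k$ and on an upper
bound for $\operatorname{diam}(D)/\varrho$.
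\end{enumerate}

We also need the standard monotonicity properties of convex gradient models, cf.~\cite{Sheffield}.
Extend $V$ by $+\infty$. The function $(a,b)\mapsto V(a-b)$ is submodular and invariant under
common translations. Hence, for every constant $\alpha\ge0$,
\[
p(\phi)\,p(\psi)\le p\big(\phi\wedge(\psi+\alpha)\big)\,p\big((\phi-\alpha)\vee\psi\big).
\]
Both configurations on the right vanish outside $\Lambda$ because $\alpha\ge 0$. Let
$S\subset\Lambda$ and let $m(\xi)=\int p(\xi,x)\,dx$ be the density of $\phi_S$. Then (C) gives
\begin{equation}
\label{eq:lattice}
m(\xi)\,m(\xi')\le m\big(\xi\wedge(\xi'+\alpha)\big)\,m\big((\xi-\alpha)\vee\xi'\big).
\end{equation}
Suppose that $\xi\le\xi'+\alpha$ and $m(\xi),m(\xi')>0$, and let $z\in\Lambda\setminus S$.
Since $\phi_z>t+\alpha$ implies $((\phi-\alpha)\vee\psi)_z>t$, we may insert the indicators of
these two events before applying (C). This gives
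\begin{equation}
\label{eq:domination}
\mu(\phi_z>t+\alpha\mid\phi_S=\xi)\le\mu(\phi_z>t\mid\phi_S=\xi')\qquad\text{for all }t\in\R .
\end{equation}

\subsubsection{Reformulation}
For $o\in\Lambda$ let $B_o$ be the set of vertices that can be reached from $o$ in at most two
steps within $\Lambda$. On these blocks the Gibbs sampler has a gap that is uniform in the
boundary values, including those which almost freeze the block.

\begin{lemma}
\label{lem:block}
For $B=B_o$ and $f\in L^2(\mu)$ we have
$\|f-\Pi_Bf\|^2\le C\sum_{v\in B}\|f-\Pi_{\{v\}}f\|^2$.
\end{lemma}

\begin{proof}
Fix the heights outside $B$ such that the section $D\subset\R^B$ of $K$ has nonempty interior.
Since $D$ is compact and closed under $\wedge$ and $\vee$, it has a smallest element $l$ and a
largest element $h$, which we extend by the fixed heights. Put $\omega_v=h_v-l_v$. Then
$0<\omega_v\le2|B|$ on $B$ and $\omega_v=0$ elsewhere.

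Consider a constraint $\phi_v-\phi_w\le1$ with $v$ or $w$ in $B$. The function
$\psi=h\wedge(l_v+d(v,\cdot))$ is $1$-Lipschitz and lies between $l$ and $h$, so it belongs to
$D$. Using $h_v\le h_w+1$ and $l_v\le l_w+1$ we find
\[
1-\psi_v+\psi_w=\min(2,\,1+h_w-l_v)\ge\min\big(2,\,\omega_v\vee\omega_w\big)
\ge c\,(\omega_v+\omega_w).
\]
There are at most $2\Delta|B|$ such constraints. The average of the corresponding points
$\psi$ satisfies each of them with margin $c\,(\omega_v+\omega_w)$. Therefore $D$ contains a
box with sides $c\,\omega_v$. Dividing $\phi_v$ by $\omega_v$, which does not affect the Gibbs
sampler, we may assume that $D$ contains a ball of radius $c$ and has diameter at most $C$.

We conclude as in \cite{KV}. Let $F\in L^2(D)$ have mean zero, let $F_v$ be its average along
the chords of $D$ in direction $v$, and take $X$ from (D). The function $\partial_vX_v$
integrates to zero on almost every such chord. Thus
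\[
\int_DF^2=\sum_{v\in B}\int_D(F-F_v)\,\partial_vX_v
\le C\Big(\sum_{v\in B}\int_D(F-F_v)^2\Big)^{1/2}\Big(\int_DF^2\Big)^{1/2}.
\]
This is the desired inequality for the uniform measure on $D$. The conditional law of $\phi_B$
has a density between $c$ and $C$ with respect to that measure. Both sides of the inequality
are sums of squared $L^2$-distances to subspaces, so they change only by bounded factors. It
remains to integrate over the heights outside $B$.
\end{proof}

Suppose now that a function $f$ with mean zero can be written as
\begin{equation}
\label{eq:decomposition}
f=\sum_{o\in\Lambda}f_o,\qquad \Pi_{B_o}f_o=0,\qquad \sum_o\|f_o\|^2\le A\|f\|^2 .
\end{equation}
Every vertex lies in at most $\Delta^2+1$ blocks, so Lemma \ref{lem:block} yields
\[
\|f\|^2=\sum_o\int(f-\Pi_{B_o}f)\,f_o\,d\mu\le\big(C\,\cE(f)\big)^{1/2}A^{1/2}\|f\| .
\]
Hence $\trel\le CA$ as soon as \eqref{eq:decomposition} is possible for all such $f$.

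\subsection{A Hardy Inequality}
\label{subsection:hardy}
Let $S\subset\Lambda$ and let $m$ be the density of $\phi_S$. For a function $g$ on $K$ and
$\xi\in\R^S$ put
\[
[g](\xi)=\Big(\int g(\xi,x)^2\,p(\xi,x)\,dx\Big)^{1/2},\qquad\text{so that}\qquad
\int[g]^2\,d\xi=\|g\|^2 .
\]
The next lemma says that, in directions in which $m$ does not decrease much, the function
$\sqrt n\,[\,|\nabla g|\,]$ can be used like a gradient of $[g]$. It reduces our problem to
one in bounded dimension.

\begin{lemma}
\label{lem:knothe}
Let $0<m(\xi)\le A\,m(\xi')$ with $A\ge1$, and put $\xi^s=(1-s)\xi+s\xi'$. Then for
$g\in C^1(K)$,
\[
[g](\xi)\le\sqrt A\,\Big([g](\xi^{1/2})
+\sqrt n\,|\xi-\xi'|_\infty\int_0^{1/2}[\,|\nabla g|\,](\xi^s)\,ds\Big).
\]
\end{lemma}

\begin{proof}
Let $\pi=p(\xi,\cdot)/m(\xi)$, $\pi'=p(\xi',\cdot)/m(\xi')$ and $\delta=|\xi-\xi'|_\infty$.
Enumerate $\Lambda\setminus S$, and let $T$ be the Knothe map \cite{Knothe} from $\pi$ to
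$\pi'$. Its $k$-th component is the increasing map which sends the $\pi$-conditional law of
the $k$-th height, given $x_1,\dots,x_{k-1}$, to its $\pi'$-conditional law, given
$T_1(x),\dots,T_{k-1}(x)$.

We claim that $|T(x)-x|_\infty\le\delta$. Suppose that this holds for the first $k-1$
components. Add the first $k-1$ vertices to $S$ and apply \eqref{eq:domination} with
$\alpha=\delta$, in both directions. It shows that the quantile functions of the two
conditional laws differ by at most $\delta$. Thus $|T_k(x)-x_k|\le\delta$, and the claim
follows by induction.

The map $T^s=(1-s)\,\mathrm{id}+sT$ is triangular and injective, with Jacobian
\[
\prod_k(1-s+s\,\partial_kT_k)\ge\prod_k(\partial_kT_k)^s=\Big(\frac{\pi(x)}{\pi'(Tx)}\Big)^s .
\]
By log-concavity of $p$, the density of the image of $p(\xi,x)\,dx$ under $T^s$, evaluated at
$T^sx$, is therefore at most
\[
m(\xi)\,\pi(x)^{1-s}\pi'(Tx)^s\le\Big(\frac{m(\xi)}{m(\xi')}\Big)^s p(\xi^s,T^sx)
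\le A\,p(\xi^s,T^sx).
\]
The segment $s\mapsto(\xi^s,T^sx)$ lies in $K$ and has speed at most $\sqrt n\,\delta$, so
\[
|g(\xi,x)|\le|g(\xi^{1/2},T^{1/2}x)|+\sqrt n\,\delta\int_0^{1/2}|\nabla g|(\xi^s,T^sx)\,ds .
\]
Taking norms in $L^2(p(\xi,x)\,dx)$ finishes the proof.
\end{proof}

\begin{proposition}
\label{prop:hardy}
Let $v_0,v_1,v_2,v_3$ be a self-avoiding path in $\Lambda$, with edges $e_1,e_2,e_3$. Then for
all $g\in H^1(K)$,
\[
\int\frac{g^2}{(s_{e_1}+s_{e_2}+s_{e_3})^2}\,d\mu\le C\big(\|g\|^2+n\|\nabla g\|^2\big).
\]
\end{proposition}

\begin{proof}
By density and Fatou's lemma we may assume $g\in C^1(K)$. Let $S=\{v_0,\dots,v_3\}$. The
density $m$ is even and log-concave, so it is maximal at $0$.

(I) Let $Q=\{q\in\R^S:|q|_\infty\le1/(32\Delta)\}$. We show that
\begin{equation}
\label{eq:center}
m(q)\ge c\,m(0)\qquad\text{for }q\in Q .
\end{equation}
By \eqref{eq:slack}, with probability at least $1/2$ all edges meeting $S$ have slack larger
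than $1/(8\Delta)$. On this event $p(\phi+2q)\ge c\,p(\phi)$, and hence
$\int\sqrt{m(\xi)m(\xi+2q)}\,d\xi\ge c$. Evenness and log-concavity give
$\sqrt{m(\xi)m(\xi+2q)}\le m(q)$ and $\sqrt{m(\xi)m(0)}\le m(\xi/2)$. Therefore
\[
c\le\sqrt{m(q)}\int\big(m(\xi)m(\xi+2q)\big)^{1/4}d\xi\le\sqrt{m(q)}\int\sqrt{m}\,d\xi
\le16\sqrt{m(q)/m(0)} .
\]

(II) We describe $\xi\in\R^S$ by the height $h=\xi_{v_0}$ and the increments
$\eta=\eta(\xi)=(\xi_{v_i}-\xi_{v_{i-1}})_{i=1}^3$. From now on all integrals over $\R^S$ are
restricted to $\eta\in[-1,1]^3$. For $q\in Q$ define
\[
\xi'=q+\alpha(h),\qquad \alpha(h)=\sgn(h)\,(|h|-4)_+ .
\]
Then $|\xi-\xi'|_\infty\le8$. We claim that $m(\xi)\le C\,m(\xi')$. For $|h|\le4$ this follows
from \eqref{eq:center}. For $h>4$ we have $\xi\ge q+\alpha(h)$, so \eqref{eq:lattice} gives
\[
m(\xi)\,m(q)\le m(\xi')\,m(\xi-\alpha(h))\le m(\xi')\,m(0),
\]
and we use \eqref{eq:center} again. The case $h<-4$ is symmetric. With $G=[g]$ and
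$H=[\,|\nabla g|\,]$, Lemma \ref{lem:knothe} shows that for all $\xi$ and all $q\in Q$,
\begin{equation}
\label{eq:GH}
G(\xi)\le C\,G(\xi^{1/2})+C\sqrt n\int_0^{1/2}H(\xi^s)\,ds .
\end{equation}

(III) The sum of the three slacks is the minimum of $|\eta-\sigma|_1$ over
$\sigma\in\{-1,1\}^3$. It is thus enough to fix $\sigma$, to put $r(\xi)=|\eta-\sigma|_1$, and
to estimate $\int G^2r^{-2}d\xi$. The function $r$ is affine on $\{\eta\in[-1,1]^3\}$, and
$1\le r(\xi')\le5$. Hence, for $0<s\le1/2$,
\begin{equation}
\label{eq:r}
\tfrac12\,r(\xi)+s\le r(\xi^s)\le r(\xi)+5s .
\end{equation}
Let $\mathbb E_q$ be the uniform average over $q\in Q$. We claim that for measurable $F\ge0$,
\begin{equation}
\label{eq:kernel}
\mathbb E_q\int F(\xi^s)\,r(\xi)^{-5/2}\,d\xi\le C\int_{\{r(\zeta)\ge s\}}F(\zeta)\,r(\zeta)^{-5/2}\,d\zeta .
\end{equation}
For fixed $q$ the map $\xi\mapsto\zeta=\xi^s$ acts by
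$h\mapsto(1-s)h+s(\alpha(h)+q_{v_0})$ and $\eta\mapsto(1-s)\eta+s\,\eta(q)$. It is injective
with Jacobian at least $1/16$, and $r(\zeta)\ge s$ on its image. After changing variables, we
have to bound the $q$-average of $r(\xi)^{-5/2}$ for fixed $\zeta$. If $r(\zeta)\ge10s$, then
$r(\xi)\ge r(\zeta)/2$ by \eqref{eq:r}. If $r(\zeta)<10s$, we use
$r(\xi)\ge|b-s\,\eta(q)|_1$, where $b=\eta(\zeta)-(1-s)\sigma$ does not depend on $q$. The
vector $\eta(q)$ has a bounded density on $\R^3$ and $5/2<3$. Consequently
\[
\mathbb E_q\,|b-s\,\eta(q)|_1^{-5/2}\le C\,s^{-5/2}\le C\,r(\zeta)^{-5/2},
\]
which proves \eqref{eq:kernel}.

(IV) By \eqref{eq:r}, $\int_0^{1/2}r(\xi^s)^{-3/2}ds\le C\,r(\xi)^{-1/2}$. We square
\eqref{eq:GH} and use the Cauchy--Schwarz inequality and $r\le6$ to get
\[
\frac{G(\xi)^2}{r(\xi)^2}\le\frac{C}{r(\xi)^{5/2}}
\Big(G(\xi^{1/2})^2+n\int_0^{1/2}r(\xi^s)^{3/2}H(\xi^s)^2\,ds\Big).
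\]
Integrating in $\xi$, averaging in $q$ and applying \eqref{eq:kernel}, we arrive at
\[
\int\frac{G^2}{r^2}\,d\xi\le C\int G^2\,d\zeta
+Cn\int_0^{1/2}\!\!\int_{\{r\ge s\}}\frac{H^2}{r}\,d\zeta\,ds
\le C\big(\|g\|^2+n\|\nabla g\|^2\big). \qedhere
\]
\end{proof}

\subsection{The Spectral Gap}
\label{subsection:gap}
We now construct the partition of unity. Regard the slacks as edge lengths. For
$o,v\in\Lambda$ let $\theta_o(v)$ be the minimum of $1$ and the lengths of all paths in
$\Lambda$ from $v$ to $\Lambda\setminus B_o$. In particular $\theta_o(v)=0$ for $v\notin B_o$.
Set
\[
\Theta(v)=\sum_{o\in\Lambda}\theta_o(v),\qquad \chi_o(v)=\frac{\theta_o(v)}{\Theta(v)} .
\]
These are functions of $\phi$. Since $\Theta(v)\ge\theta_v(v)$, and a self-avoiding path from
$v$ to $\Lambda\setminus B_v$ has at least three edges,
\begin{equation}
\label{eq:Theta}
\Theta(v)^{-2}\le1+\sum(s_{e_1}+s_{e_2}+s_{e_3})^{-2},
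\end{equation}
where the sum runs over the at most $\Delta^3$ self-avoiding three-step paths from $v$ in
$\Lambda$. For a vector field $u$ we write $\chi_ou$ for the field with components
$\chi_o(v)u_v$.

\begin{lemma}
\label{lem:partition}
Let $u\in H^1(K;\R^\Lambda)$. Then $\chi_ou\in H^1(K;\R^\Lambda)$, $\sum_o\chi_ou=u$, and
\begin{equation}
\label{eq:local}
\|\dv_\mu(\chi_ou)\|^2\le C\sum_{v\in B_o}\big(\|u_v\|^2+n\|\nabla u_v\|^2\big).
\end{equation}
Suppose in addition that $u_v=u_w$ on the facets $\{\phi_v-\phi_w=\pm1\}$ whenever
$v\in B_o$. Then $\chi_ou$ is tangent and $\Pi_{B_o}\dv_\mu(\chi_ou)=0$.
\end{lemma}

\begin{proof}
In the definition of $\theta_o(v)$ it suffices to consider self-avoiding paths stopped at their
first exit from $B_o$. So $\theta_o(v)$ is a $C$-Lipschitz function of $\phi$, and it depends
only on the heights within distance $3$ of $o$. It follows that $0\le\chi_o(v)\le1$ and
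$|\nabla\chi_o(v)|\le C/\Theta(v)$. By \eqref{eq:Theta} and Proposition \ref{prop:hardy},
\[
\|\nabla(\chi_o(v)u_v)\|^2\le C\big(\|u_v\|^2+n\|\nabla u_v\|^2\big).
\]
This proves that $\chi_ou\in H^1$, and it proves \eqref{eq:local}.

In the relative interior of a facet, at most one edge with both endpoints in $\Lambda$ has
slack zero. By \eqref{eq:Theta}, $\chi_o$ is locally Lipschitz up to such boundary points, and
the trace of $\chi_ou$ is the product of the traces. Consider a facet belonging to the edge
$\{v,w\}$. If neither endpoint lies in $B_o$, both components of $\chi_ou$ vanish. So let
$v\in B_o$. If $w\notin\Lambda$, then $u_v=0$ on the facet. If $w\in\Lambda$, the edge has
length zero, so $\theta_{o'}(v)=\theta_{o'}(w)$ for all $o'$, and hence
$\chi_o(v)u_v=\chi_o(w)u_w$. Thus $\chi_ou$ is tangent. Its components vanish outside $B_o$.
By \eqref{eq:ibp}, $\dv_\mu(\chi_ou)$ is orthogonal to all smooth functions of the heights
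outside $B_o$.
\end{proof}

\begin{theorem}
\label{thm:comparison}
Under the assumptions of section \ref{subsection:setting},
\[
\kappa\le\trel\le C\,(\kappa+n),
\]
where $\kappa$ is the largest eigenvalue of the covariance matrix of $\mu$ and $C$ depends only
on $\Delta$ and $V$.
\end{theorem}

\begin{proof}
Given the other heights, $\phi_v$ ranges over an interval of length at most $2$. Hence
$\cE(a\cdot\phi)\le|a|^2$ for $a\in\R^\Lambda$, which gives the lower bound.

For the upper bound let $f\in L^2(\mu)$ have mean zero, take $u$ from \eqref{eq:neumann}, and
put $f_o=-\dv_\mu(\chi_ou)$. By Lemma \ref{lem:partition} we have $\sum_of_o=f$,
$\Pi_{B_o}f_o=0$ and
\[
\sum_o\|f_o\|^2\le C\big(\|u\|^2+n\|\nabla u\|^2\big)\le C\,(\kappa+n)\|f\|^2 .
\]
This is \eqref{eq:decomposition} with $A=C(\kappa+n)$.
\end{proof}

\section{The Square Lattice}
\label{section:lattice}
From now on the graph is $\Z^2$, so constants depend only on $V$. In view of Theorem
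\ref{thm:comparison}, it remains to estimate $\kappa$.

\subsection{Bounds on Steep Regions}
\label{subsection:steep}
For $z\in\Z^2$ put
\[
\ell_z=2-\max_{w\sim z}\phi_w+\min_{w\sim z}\phi_w\in[0,2].
\]
For $z\in\Lambda$ this is the length of the interval available to $\phi_z$. The following
lemma is related to the rarity of extremal edges proved by reflection arguments in \cite{CP}.
We derive it from a quantitative use of log-concavity, in the spirit of \cite{MaP}.

\begin{lemma}
\label{lem:chords}
Let $S\subset\Lambda$ consist of $k\ge1$ pairwise nonadjacent vertices. Then for $t>0$,
\[
\mu\Big(\prod_{z\in S}\ell_z\le t^k\Big)\le(Ct)^k .
\]
\end{lemma}

\begin{proof}
Let $x=\phi_{\Lambda\setminus S}$ and let $\Omega$ be the corresponding projection of $K$. The
$\ell_z$, $z\in S$, are nonnegative concave functions of $x\in\Omega$. Denote their product by
$P$. Integrating out the heights in $S$, we see that the density $\rho$ of $x$ lies between
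$C^{-k}\rho_0P$ and $C^k\rho_0P$ for a log-concave function $\rho_0$ on $\Omega$.

Since $\ell_z\ge\min_{e\ni z}s_e$, \eqref{eq:slack} gives $\int\log(2/\ell_z)\,d\mu\le C$. By
Markov's inequality there is $c_1>0$ such that $\Omega_1=\{P\ge c_1^k\}$ has probability at
least $1/2$. Let $\Omega_0=\{P\le t^k\}$. For $x\in\Omega_0$ and $x'\in\Omega_1$,
\[
P\Big(\frac{x+x'}2\Big)\ge2^{-k}P(x')\ge\Big(\frac{c_1}{4t}\Big)^{k/2}\sqrt{P(x)P(x')} .
\]
Hence $\rho(\frac{x+x'}2)\ge(Ct)^{-k/2}\sqrt{\rho(x)\rho(x')}$. The Pr\'ekopa--Leindler
inequality yields $\mu(\Omega_0)\mu(\Omega_1)\le(Ct)^k$.
\end{proof}

\begin{lemma}
\label{lem:cone}
For $v\in\Lambda$ let $N_v$ be the number of $z\in\Z^2$ with $|\phi_z-\phi_v|\ge d(v,z)-4$.
For every $A\ge1$, the integral $\int A^{N_v}d\mu$ is bounded by a constant depending only on
$A$ and $V$.
\end{lemma}

\begin{proof}
Translate so that $v=0$. Put $D(z)=d(0,z)-(\phi_z-\phi_0)$ and $\Gamma=\{z:D(z)\le4\}$. By
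symmetry and the Cauchy--Schwarz inequality, it suffices to bound the exponential moments of
$|\Gamma|$.

The function $D$ is nonnegative and does not decrease along steps away from $0$. So $\Gamma$
contains with each point $z$ the lattice rectangle spanned by $0$ and $z$. In particular
$\Gamma$ is connected. If $|\Gamma|=M$, every $z\in\Gamma$ has a coordinate of modulus at most
$\sqrt M$. Thus $\Gamma$ is covered by the half-lines $\{(\pm i,j):i\ge0\}$ and
$\{(j,\pm i):i\ge0\}$ with $|j|\le\sqrt M$, of which there are at most $12\sqrt M$.

Each of these half-lines meets $\Gamma$, if at all, in an initial segment $z_0,\dots,z_l$. For
$0<i<l$,
\[
\ell_{z_i}\le2-(\phi_{z_{i+1}}-\phi_{z_{i-1}})=D(z_{i+1})-D(z_{i-1}),
\]
so $\sum_{i=0}^l\ell_{z_i}\le12$. If $z_i$ and $z_{i'}$ both lie outside $\Lambda$, then
$|i-i'|=|D(z_i)-D(z_{i'})|\le4$. Altogether,
\[
\sum_{z\in\Gamma}\ell_z\le C\sqrt M,\qquad|\Gamma\setminus\Lambda|\le C\sqrt M .
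\]
For large $M$, the larger parity class $S$ of $\Gamma\cap\Lambda$ therefore has at least $M/4$
elements, and the geometric mean of $(\ell_z)_{z\in S}$ is at most $C/\sqrt M$. There are at
most $C^M$ connected sets of size $M$ containing $0$. Lemma \ref{lem:chords} and a union bound
give $\mu(|\Gamma|=M)\le C^MM^{-M/8}$ for $M\ge C$, which decays faster than any exponential.
\end{proof}

\subsection{Bounds on the Covariance}
\label{subsection:cov}

\begin{lemma}
\label{lem:edge}
Let $v\in\Lambda$ and $w\sim v$. If $g\in H^1(K)$ has trace zero on the facet
$\{\phi_v-\phi_w=1\}$, then $\int|g|\,d\mu\le C\|\nabla g\|$.
\end{lemma}

\begin{proof}
Let $K'\supset K$ be obtained by relaxing the inequality $\phi_v-\phi_w\le1$ to
$\phi_v-\phi_w\le2$. If $w\notin\Lambda$, this inequality reads $\phi_v\le1$, and we relax it
for all edges from $v$ to the complement of $\Lambda$. The extension of $g$ by zero belongs to
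$H^1(K')$.

We move each $\phi\in K$ across the facet by a local modification. If $w\in\Lambda$, let
$q=\one_{\{v\}}-\one_{\{w\}}$. If $w\notin\Lambda$, let $q$ be equal to $2$ at $v$, to $1$ at
the neighbors of $v$ in $\Lambda$, and to $0$ elsewhere. In both cases $q\in K'$ and
$q_v-q_w=2$. Put $\alpha=\sgn(\phi_v)(|\phi_v|-2)_+$, and let $\bar\phi_z$ be the point closest
to $\phi_z$ in the closed interval with center $\alpha$ and radius $(d(v,z)-2)_+$. Then
$\bar\phi$ is $1$-Lipschitz and equals $\alpha$ within distance $2$ of $v$. It vanishes at
every $z\notin\Lambda$, because $|\phi_v|\le d(v,z)$ for such $z$. Hence $\psi=\bar\phi+q$ lies
in $K'$ and satisfies $\psi_v-\psi_w=2$. Moreover, $|\psi-\phi|_\infty\le6$, and $\psi$ differs
from $\phi$ only at vertices counted by $N=N_v(\phi)$.

For $0\le s\le3/4$ let $\Phi_s(\phi)=(1-s)\phi+s\psi$. This map is continuous and piecewise
affine. Its $v$-component is a strictly increasing function of $\phi_v$. For fixed $\phi_v$,
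its $z$-component is a strictly increasing function of $\phi_z$ alone. So $\Phi_s:K\to K'$ is
bi-Lipschitz onto its image, with Jacobian $J_s\ge4^{-N}$. Only edges meeting the $N$ vertices
above are affected, so that
\[
p(\phi)\le C_1^N\,J_s(\phi)\,p(\Phi_s\phi)\qquad\text{whenever }\Phi_s\phi\in K ,
\]
with $C_1$ depending only on $V$. The point $\Phi_{3/4}\phi$ lies outside $K$, where $g$
vanishes. Approximating $g$ by smooth functions in $H^1(K')$, we obtain
\[
\int|g|\,d\mu\le6\int_0^{3/4}\!\!\int\sqrt N\,|\nabla g|(\Phi_s\phi)\,\mu(d\phi)\,ds .
\]
Since $\nabla g=0$ outside $K$, the Cauchy--Schwarz inequality and a change of variables bound
the inner integral by $(\int NC_1^Nd\mu)^{1/2}\|\nabla g\|$. Now apply Lemma \ref{lem:cone}.
\end{proof}

The lower bound in the next proposition is of Mermin--Wagner type. Shifts that adapt to the
configuration in order to respect hard constraints were introduced in \cite{Richthammer} and
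applied to random surfaces in \cite{MP}. Here the partition of unity supplies such a shift.

\begin{proposition}
\label{prop:cov}
We have $\kappa\le Cn$. If $\Lambda$ contains an $L\times L$ square with $L\ge200$, then
$\kappa\ge cL^2$.
\end{proposition}

\begin{proof}
We begin with the upper bound. Let $f=a\cdot\phi$, which has mean zero by symmetry. Take $u$
from \eqref{eq:neumann} and let $\bar u=\int u\,d\mu$, a function on $\Z^2$ vanishing outside
$\Lambda$. By \eqref{eq:ibp}, $\|f\|^2=a\cdot\bar u$. Since $u$ is tangent, Lemma
\ref{lem:edge} applies to $u_v-u_w$ and gives
\[
\sum_{\{v,w\}\in E}(\bar u_v-\bar u_w)^2\le C\|\nabla u\|^2\le C\|f\|^2 .
\]
Each $\bar u_z^2$ is at most the product of the total variations of $\bar u$ on the row and on
the column through $z$. Summing over $z$ and using $|E|\le4n$, we get
\[
|\bar u|\le\sum_{\{v,w\}\in E}|\bar u_v-\bar u_w|\le C\sqrt n\,\|f\| .
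\]
Thus $\|f\|^2\le Cn|a|^2$.

For the lower bound let $z_*$ be the center of the square and put
$a_o=(1-4|o-z_*|_\infty/L)_+$. The support of $a$ is at distance more than $20$ from the
complement of $\Lambda$. Let $\one$ be the vector field all of whose components in $\Lambda$
equal one, and let
\[
g_o=\dv_\mu(\chi_o\one),\qquad M_{oo'}=\int g_og_{o'}\,d\mu\qquad(o,o'\in\Lambda).
\]
By \eqref{eq:local}, $|M_{oo'}|\le C$. The function $g_{o'}$ depends only on the heights within
distance $7$ of $o'$. The sum $\sum_{o'}g_{o'}=\dv_\mu\one$ depends only on the heights
adjacent to the complement of $\Lambda$, because the contributions of edges inside $\Lambda$
cancel. If $a_o\ne0$, the second part of Lemma \ref{lem:partition} applies and gives
$\Pi_{B_o}g_o=0$. For such $o$ we conclude that $M_{oo'}=0$ when $d(o,o')>9$, and that
$\sum_{o'}M_{oo'}=0$. The field $X=\sum_oa_o\chi_o\one$ is tangent, and
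\[
\|\dv_\mu X\|^2=\sum_{o,o'}a_oa_{o'}M_{oo'}=-\frac12\sum_{o,o'}(a_o-a_{o'})^2M_{oo'}\le C,
\]
since the last sum has at most $CL^2$ nonzero terms, each of size at most $CL^{-2}$. The
component $X_v$ is a convex combination of the $a_o$ with $d(o,v)\le2$. Hence
$a\cdot X\ge cL^2$, and \eqref{eq:ibp} yields
\[
cL^2\le\int a\cdot X\,d\mu\le\|a\cdot\phi\|\,\|\dv_\mu X\|\le C\sqrt\kappa\,|a|\le C\sqrt\kappa\,L .
\qedhere
\]
\end{proof}

\subsection{Diffusive Relaxation}
\label{subsection:final}

\begin{theorem}
\label{thm:square}
Let $V\in C^2([-1,1])$ be even and convex. There are $c,C>0$, depending only on $V$, such that
for every finite nonempty $\Lambda\subset\Z^2$ the measure \eqref{eq:model} satisfies
\[
\Var_\mu(f)\le C\,|\Lambda|\sum_{v\in\Lambda}\|f-\Pi_{\{v\}}f\|^2
\qquad\text{for all }f\in L^2(\mu).
\]
For $\Lambda=\{1,\dots,L\}^2$ and all $L\ge1$,
\[
c\,L^2\le\trel\le C\,L^2 .
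\]
\end{theorem}

\begin{proof}
Combine Theorem \ref{thm:comparison} with Proposition \ref{prop:cov}. For $L<200$ the lower
bound follows from $\trel\ge1$, which is seen by testing with $f=\phi_v$.
\end{proof}

\begin{remark}\leavevmode
\begin{enumerate}
\item If the initial law has a density $\rho\in L^2(\mu)$, then on the square the total
variation distance to $\mu$ at time $t$ is at most $\|\rho-1\|\,e^{-t/(CL^2)}$. Up to the
constant, this exponential rate cannot be improved. We do not determine the order of the mixing
time from the worst initial configuration.
\item The KLS inequality is used only for the last bound in \eqref{eq:neumann}. With Klartag's
earlier estimate \cite{Klartag} in its place, the same proof gives $\trel\le CL^2\log(2L)$.
\item For boxes in $\Z^d$ with $d\ge3$, the term $n=L^d$ in Theorem \ref{thm:comparison}
exceeds the expected order $L^2$. It comes from the factor $\sqrt n$ in Lemma \ref{lem:knothe},
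and the argument does not give the diffusive order there.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{AT} A. Aggarwal and F. Toninelli. Mixing times for Glauber dynamics of lozenge tilings
of the hexagon. arXiv:2605.26664, 2026.

\bibitem{Amit} Y. Amit. Convergence properties of the Gibbs sampler for perturbations of
Gaussians. \emph{Ann. Statist.} 24 (1996).

\bibitem{AP} C. Andrieu and S. Power. A direct approach to transferring Poincar\'e inequalities
from diffusions to Markov chains. arXiv:2612.42881, 2026.

\bibitem{ALZ} F. Ascolani, H. Lavenant and G. Zanella. Entropy contraction of the Gibbs sampler
under log-concavity. arXiv:2410.00858, 2024.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e
constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the
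Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. L. Lebowitz. The statistical mechanics of
anharmonic lattices. \emph{Bull. Inst. Internat. Statist.} 46 (1975).

\bibitem{CLL} P. Caputo, C. Labb\'e and H. Lacoin. Spectral gap and cutoff phenomenon for the
Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. \emph{Ann. Inst. Henri
Poincar\'e Probab. Stat.} 58 (2022).

\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli. Mixing times of monotone surfaces
and SOS interfaces: a mean curvature approach. \emph{Comm. Math. Phys.} 311 (2012).

\bibitem{CP} O. Cohen-Alloro and R. Peled. Rarity of extremal edges in random surfaces and other
theoretical applications of cluster algorithms. \emph{Ann. Appl. Probab.} 30 (2020).

\bibitem{Galdi} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the
Navier--Stokes Equations.} 2nd ed., Springer, 2011.

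\bibitem{GG} S. Ganguly and R. Gheissari. Cutoff for the Glauber dynamics of the lattice free
field. \emph{Probab. Math. Phys.} 4 (2023).

\bibitem{Grisvard} P. Grisvard. \emph{Elliptic Problems in Nonsmooth Domains.} Pitman, 1985.

\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation
inequalities. I. Multivariate totally positive distributions. \emph{J. Multivariate Anal.} 10
(1980).

\bibitem{Klartag} B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets.
\emph{Ars Inven. Anal.} (2023).

\bibitem{Knothe} H. Knothe. Contributions to the theory of convex bodies. \emph{Michigan Math.
J.} 4 (1957).

\bibitem{KM} A. V. Kolesnikov and E. Milman. Brascamp--Lieb-type inequalities on weighted
Riemannian manifolds with boundary. \emph{J. Geom. Anal.} 27 (2017).

\bibitem{KV} Y. Kook and S. S. Vempala. Spectral gaps of hit-and-run and coordinate hit-and-run.
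arXiv:2608.16878, 2026.

\bibitem{MaP} A. Magazinov and R. Peled. Concentration inequalities for log-concave
distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50 (2022).

\bibitem{MP} P. Mi\l o\'s and R. Peled. Delocalization of two-dimensional random surfaces with
hard-core constraints. \emph{Comm. Math. Phys.} 340 (2015).

\bibitem{Richthammer} T. Richthammer. Translation-invariance of two-dimensional Gibbsian point
processes. \emph{Comm. Math. Phys.} 274 (2007).

\bibitem{Sheffield} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains.
\emph{Ann. Appl. Probab.} 14 (2004).

\end{thebibliography}

\end{document}
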